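\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\qv}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The Obukhov--Corrsin Threshold for Anomalous Dissipation\\ of Passive Scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the H\"older exponents at which a passive scalar can dissipate anomalously.
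For each $\alpha\in[0,1)$ we construct an incompressible $C^\alpha([0,T]\times\T^d)$ velocity field which, for every diffusivity, removes all but an arbitrarily small fraction of the energy of every mean-zero datum.
Solutions with smooth data stay bounded in $L^\infty_tC^\beta_x$ for all $\beta<(1-\alpha)/2$, uniformly in the diffusivity, and rough data are regularized.
This answers a question of Drivas, Elgindi, Iyer and Jeong.
We also prove that the endpoint cannot be reached: for any incompressible $L^1_tC^\alpha_x$ velocity, a uniform bound in $L^\infty_tC^{(1-\alpha)/2}_x$ forces the dissipation at diffusivity $\kappa$ to be $O(1/\log\log\kappa^{-1})$.
\end{abstract}

\section{Introduction}

Let $u$ be a divergence-free vector field on the torus $\T^d$, and let $\theta^\kappa$ solve
\begin{equation}\label{e:ad}
  \partial_t\theta^\kappa+u\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa,\qquad \theta^\kappa(0)=\theta_0,
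\end{equation}
with diffusivity $\kappa>0$. For bounded $u$ the solution obeys the energy balance
\begin{equation}\label{e:energy}
  |\theta^\kappa(t)|_{L^2}^2+2\kappa\int_0^t|\nabla\theta^\kappa|_{L^2}^2\rmd s=|\theta_0|_{L^2}^2 .
\end{equation}
The dissipation is called \emph{anomalous} if the second term does not tend to zero with $\kappa$.
The theory of Obukhov and Corrsin \cite{Obukhov,Corrsin} predicts that a turbulent velocity with H\"older exponent $\alpha$ produces anomalous dissipation, and that the scalar then has H\"older exponent
\[
  \beta_*:=\frac{1-\alpha}{2}
\]
uniformly in $\kappa$.

Drivas, Elgindi, Iyer and Jeong \cite[Theorem 1]{DEIJ} gave the first deterministic example of anomalous dissipation.
Their velocity lies in $L^1_tC^\alpha_x$, their data are close to an eigenfunction of the Laplacian, and their scalars have no uniform H\"older regularity.
They also showed that, for $u\in L^1_tC^\alpha_x$, a uniform bound on $\theta^\kappa$ in $L^\infty_tC^\beta_x$ with $\beta>\beta_*$ excludes an anomaly \cite[Theorem 4]{DEIJ}.
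In \cite[\S5]{DEIJ} they asked whether, for each $\alpha\in(0,1)$, some $u\in L^1_tC^\alpha_x$ allows such a bound for every $\beta<\beta_*$ while the dissipation has a positive lower limit as $\kappa\to0$.
We show that the answer is yes, and that it becomes no at $\beta=\beta_*$.

\subsection{Main Results}

Our first result gives one velocity field that works for all data, all diffusivities and all exponents below $\beta_*$.

\begin{theorem}[Universal dissipation with optimal regularity]\label{t:main}
Let $T>0$, $d\ge2$, $\alpha\in[0,1)$ and $\eps\in(0,1)$. There is a divergence-free $u\in C^\alpha([0,T]\times\T^d)$ with the following properties.
\begin{enumerate}
\item[(i)] There are numbers $\chi(t)>0$, with $2\chi(T)\ge1-\eps$, such that for all $\kappa>0$, all $t\in(0,T]$ and all mean-zero $\theta_0\in L^2(\T^d)$,
\begin{equation}\label{e:anomaly}
  \kappa\int_0^t|\nabla\theta^\kappa|_{L^2}^2\rmd s\ge\chi(t)\,|\theta_0|_{L^2}^2 .
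\end{equation}
\item[(ii)] Whenever $0<\beta<\gamma<\beta_*$, there is a constant $C$ such that for all $\kappa>0$, all $t\in(0,T]$ and all $\theta_0$,
\begin{gather}
  |\theta^\kappa(t)|_{C^\beta}\le C|\theta_0|_{C^\gamma},\label{e:holder}\\
  |\theta^\kappa(t)|_{C^\beta}\le Ct^{-\frac{\gamma}{1-\alpha}}|\theta_0|_{L^\infty},\qquad
  |\theta^\kappa(t)|_{H^\beta}\le Ct^{-\frac{\gamma}{1-\alpha}}|\theta_0|_{L^2}.\label{e:smoothing}
\end{gather}
In particular $|\theta^\kappa|_{L^2([0,T];H^\beta)}\le C|\theta_0|_{L^2}$ for every $\beta<\beta_*$.
\end{enumerate}
\end{theorem}

\begin{remark*}
The velocity in \cite{DEIJ} is smooth for $t<T$. That property has to be given up here. For bounded $u$, the bound \eqref{e:holder} makes $\{\theta^\kappa\}_{\kappa\le1}$ precompact in $C([0,T]\times\T^d)$, so the limit cannot lose energy at a single instant (compare \cite{HR2}).
\end{remark*}

The second result concerns arbitrary velocity fields, and shows that the range $\beta<\beta_*$ in \eqref{e:holder} cannot be enlarged.
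We write $[\,\cdot\,]_\alpha$ for the spatial H\"older seminorm. A \emph{weak solution} is a distributional solution in $C_w([0,T];L^2)$. Uniqueness and \eqref{e:energy} are not assumed.

\begin{theorem}[No anomaly at the critical exponent]\label{t:endpoint}
Let $T>0$, $d\ge2$ and $\alpha\in[0,1)$. There are $C,\kappa_0>0$, depending only on $\alpha,d,T$, such that the following holds.
If $u\in L^1([0,T];C^\alpha(\T^d))$ is divergence free, $\theta_0\in C^{\beta_*}(\T^d)$ and $0<\kappa<\kappa_0$, then every weak solution of \eqref{e:ad} satisfies
\begin{equation}\label{e:endpoint}
  \kappa\int_0^T|\nabla\theta^\kappa|_{L^2}^2\rmd t\le\frac{C}{\log\log\kappa^{-1}}
  \int_0^T\bigl(1+[u(t)]_\alpha\bigr)\bigl([\theta^\kappa(t)]_{\beta_*}^2+[\theta_0]_{\beta_*}^2\bigr)\rmd t .
\end{equation}
\end{theorem}

By H\"older's inequality in time, the two theorems give the following classification.

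\begin{corollary}[The exact threshold]\label{c:threshold}
Let $d\ge2$, $\alpha\in[0,1)$, $\beta\in(0,1)$, and let $p,r\in[1,\infty]$ satisfy $\frac1p+\frac2r\le1$.
Anomalous dissipation occurs for some divergence-free $u\in L^p_tC^\alpha_x$ and some $\theta_0\in C^\beta$, with $\theta^\kappa$ bounded in $L^r_tC^\beta_x$ uniformly in $\kappa$, if and only if
\[
  \alpha+2\beta<1 .
\]
\end{corollary}

\subsection{Connections with Earlier Work}

The case $\alpha+2\beta>1$ of Corollary \ref{c:threshold} is known, and follows from the commutator estimate of Constantin, E and Titi \cite{CET,Eyink,DEIJ}.
When $\alpha+2\beta=1$, that estimate only shows that the dissipation is bounded.
The critical case is treated in \cite[Theorem 4]{DEIJ} under the additional hypothesis $u\in L^1_{\rm loc}([0,T);W^{1,\infty})$, which Theorem \ref{t:endpoint} removes.

For $\alpha+2\beta<1$, Colombo, Crippa and Sorella \cite{CCS} constructed examples with $\frac1p+\frac2r=1$ and $2\le r\le4$. Elgindi and Liss \cite{EL} treated all smooth data for $(p,r)=(\infty,2)$.
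These flows dissipate at one instant, so their scalar bounds cannot be uniform in time.
(See also the survey \cite{Drivas}, where sharpness is stated in terms of the limiting scalar.)
Armstrong and Vicol \cite{AV} obtained dissipation spread out in time by iterated homogenization, for $\alpha<1/3$ and along a sequence of diffusivities.

The result closest to Theorem \ref{t:main} is that of Burczak, Sz\'ekelyhidi and Wu \cite{BSW}, who developed the method of \cite{AV}.
Given $\alpha<1/3$ and $\beta<\beta_*$, they construct a $C^\alpha$ field on $\T^2$ and a sequence $\kappa_q\to0$ along which the dissipation is anomalous and $\theta^{\kappa_q}$ is bounded in $L^\infty_tC^\beta_x$. Their dissipation rate depends on the length scale of the datum.
They also single out a lower bound for all $\kappa$ and all $t>0$, as in \eqref{e:anomaly}, as apparently out of reach of that method.
Theorem \ref{t:main} covers all $\alpha<1$ and all $\kappa>0$, with a rate independent of the datum.

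Hess-Childs and Rowan \cite{HR1,HR2} constructed $L^\infty_tC^\alpha_x$ fields that dissipate all the energy of every datum as $\kappa\to0$, although without uniform H\"older bounds on the scalar.
In \cite{HR2} they prove regularization from $L^2$ to $L^2_tH^{c(1-\alpha)^2}_x$ for some $c<1/2$. They expect that some flows regularize up to the exponent $\beta_*$, as happens in the Kraichnan model \cite{GGM}.
Theorem \ref{t:main} reaches every exponent below $\beta_*$.
In other directions, Liss, Luan and Tan \cite{LLT} found the sharp modulus of continuity of the velocity when no regularity is asked of the scalar, and a random model with sweeping is analyzed in \cite{FM,DeLellis}.

\subsection{Ideas of the Proofs}

Our velocity consists of alternating shears, as in \cite{Pierrehumbert,DEIJ}.
From \cite{AV} we take the idea that each scale should provide an eddy diffusivity for the next larger one. From \cite{HR1,HR2} we take the idea of starting at the finest scales in order to handle rough data.
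In our example the scales are nested in time and never act simultaneously: between two shears at one scale we run the whole construction at the next scale.
The inner construction is an almost perfect low-pass filter. A shear placed between two such filters acts as a Fourier multiplier, so no correctors are needed.
Regularity then follows from the maximum principle for difference quotients along the period lattice of the flow.

For Theorem \ref{t:endpoint} we use that the scalar is a martingale along backward stochastic trajectories, and that its quadratic variation measures the dissipation. This is the fluctuation--dissipation relation of Drivas and Eyink \cite{DE}.
A mollification argument, like the one used by Isett \cite{Isett} for the Euler equations, shows that at the critical exponent the scalar is essentially $\frac12$-H\"older along trajectories. It therefore has bounded $2$-variation.
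A nonconstant continuous martingale cannot have this property, because Brownian motion misses it by an iterated logarithm \cite{Taylor}.

\subsection{Notation and Plan of the Paper}

We give $\T^d=\R^d/2\pi\Z^d$ the normalized Lebesgue measure, and identify functions on $\T^d$ with periodic functions on $\R^d$. We write
\[
  [f]_\alpha=\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\alpha},\qquad
  |f|_{\dot W^{1,p}}=\max_i|\partial_if|_{L^p},\qquad
  \osc_If=\sup_If-\inf_If .
\]
Theorem \ref{t:endpoint} is proved in \S\ref{s:endpoint} and Theorem \ref{t:main} in \S\ref{s:example}. The two sections are independent. In \S\ref{s:discussion} we return to the Obukhov--Corrsin theory and state what remains open.

\section{A Criterion Excluding Anomalous Dissipation}\label{s:endpoint}

In this section $\beta=\beta_*$, so that $\alpha+\beta-1=-\beta$, and constants depend only on $\alpha,d,T$.
We may assume that the right side of \eqref{e:endpoint} is finite.
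It is enough to prove \eqref{e:endpoint} with $[\theta_0]_\beta$ replaced by an arbitrary larger number. After subtracting the mean and dividing by that number, we have $[\theta_0]_\beta\le1$ and $|\theta_0|_{L^\infty}\le C$.

Reverse time by setting $\vt(s)=\theta^\kappa(T-s)$ and $v(s)=-u(T-s)$, so that
\begin{equation}\label{e:backward}
  \partial_s\vt+v\cdot\nabla\vt+\kappa\Delta\vt=0 .
\end{equation}
Put
\[
  a(s)=[v(s)]_\alpha,\qquad b(s)=\max\{1,[\vt(s)]_\beta\},\qquad Q=\int_0^T(1+a)b^2\rmd s\in[T,\infty).
\]
Then $b(T)=1$, and $b$ is lower semicontinuous because $\vt$ is weakly continuous.
We must bound the dissipation by $CQ/\log\log\kappa^{-1}$.

Let $f_\ell=\varphi_\ell*f$ denote a standard spatial mollification. For every $\ell>0$ we have the pointwise estimates \cite{CET}
\begin{equation}\label{e:moll}
  |\vt-\vt_\ell|\le b\ell^\beta,\qquad |\nabla\vt_\ell|\le Cb\ell^{\beta-1},\qquad
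  |(v\vt)_\ell-v_\ell\vt_\ell|\le Cab\,\ell^{\alpha+\beta}.
\end{equation}

\subsection{The Scalar as a Martingale}

Since $u$ is only integrable in time, we obtain trajectories from the superposition principle of Trevisan \cite[Theorem 2.5]{Trevisan}, which states the following.
Let $\mathcal L_s=\mathsf A(s,y):\nabla^2+\mathsf B(s,y)\cdot\nabla$ have Borel coefficients on $[0,T]\times\R^m$, with $\mathsf A$ symmetric and nonnegative.
Let $(\mu_s)_{s\in[0,T]}$ be a narrowly continuous family of probability measures solving $\partial_s\mu_s=\mathcal L_s^*\mu_s$ in distributions, with $\int_0^T\!\int(|\mathsf A|+|\mathsf B|)\rmd\mu_s\rmd s<\infty$.
Then the martingale problem for $\mathcal L_s$ has a solution with continuous paths whose law at each time $s$ is $\mu_s$.
The same holds on $\T^d\times\R$, by embedding $\T^d$ in $\R^{2d}$.

\begin{lemma}\label{l:martingale}
We have $\vt\in L^2([0,T];H^1)$, and there is a continuous adapted process $(X,M)$ in $\T^d\times\R$ with the following properties.
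\begin{enumerate}
\item[(a)] For each $s$, $X_s$ is uniformly distributed and $M_s=\vt(s,X_s)$ almost surely.
\item[(b)] $M$ is a martingale, $|M|\le|\theta_0|_{L^\infty}$, and $\E\qv M_T=2\kappa\int_0^T|\nabla\vt|_{L^2}^2\rmd s$.
\item[(c)] For $f\in W^{1,1}([0,T];C^2(\T^d))$, the process
\[
  W^f_s=f(s,X_s)-f(0,X_0)-\int_0^s(\partial_sf+v\cdot\nabla f+\kappa\Delta f)(s',X_{s'})\rmd s'
\]
is a martingale with $\E\qv{W^f}_T=2\kappa\int_0^T|\nabla f|_{L^2}^2\rmd s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_\ell=(v\vt)_\ell-v_\ell\vt_\ell$, and let $\Phi(x,z)$ be smooth on $\T^d\times\R$ with bounded second derivatives.
Mollifying \eqref{e:backward} and multiplying by $\partial_z\Phi(x,\vt_\ell)$ gives
\begin{equation}\label{e:renorm}
  \frac{\mathrm d}{\mathrm ds}\int\Phi\rmd x
  =\int v_\ell\cdot\nabla_x\Phi+(\kappa\nabla\vt_\ell+c_\ell)\cdot\bigl(\nabla_x\partial_z\Phi+\partial_z^2\Phi\,\nabla\vt_\ell\bigr)\rmd x,
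\end{equation}
where $\Phi$ and its derivatives are evaluated at $(x,\vt_\ell)$.
By \eqref{e:moll}, for $\ell\le1$ the terms containing $c_\ell$ are bounded by $C_\Phi ab^2$, which is integrable in time.
The choice $\Phi=z^2$ thus bounds $\nabla\vt_\ell$ in $L^2_{s,x}$ uniformly in $\ell$, so $\vt\in L^2_sH^1_x$.
The terms containing $c_\ell$ are also at most $C_\Phi ab\,\ell^{\alpha+\beta}(1+|\nabla\vt|_{L^2})$, which tends to zero for almost every $s$.
We may therefore integrate \eqref{e:renorm} between any two times and let $\ell\to0$, using dominated convergence.
Adding $\kappa$ times the identity $\int\Delta_x\Phi+\nabla\vt\cdot\nabla_x\partial_z\Phi\rmd x=0$, we obtain for all $s_1<s_2$
\begin{equation}\label{e:FP}
  \int\Phi(x,\vt(s,x))\rmd x\,\Big|_{s=s_1}^{s=s_2}=\int_{s_1}^{s_2}\!\!\int(\mathcal L_s\Phi)(x,\vt(s,x))\rmd x\rmd s,
\end{equation}
where
\[
  \mathcal L_s=v\cdot\nabla_x+\kappa\bigl(\Delta_x+2\nabla\vt\cdot\nabla_x\partial_z+|\nabla\vt|^2\partial_z^2\bigr).
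\]
With $\Phi=z^2$ this is the energy balance \eqref{e:energy}. With a convex $\Phi(z)\ge0$ that vanishes exactly for $|z|\le|\theta_0|_{L^\infty}$, it gives $|\vt|\le|\theta_0|_{L^\infty}$.

Let $\mu_s$ be the image of $\mathrm dx$ under $x\mapsto(x,\vt(s,x))$. By \eqref{e:FP} it is narrowly continuous and solves $\partial_s\mu_s=\mathcal L_s^*\mu_s$.
The second order part of $\mathcal L_s$ has the nonnegative quadratic form $(\xi,\eta)\mapsto\kappa|\xi+\eta\nabla\vt|^2$, and the coefficients are integrable.
The superposition principle now provides $(X,M)$ satisfying (a).
By continuity $|M|\le|\theta_0|_{L^\infty}$, and testing with a truncation of $z$ shows that $M$ is a martingale. Since $\E\qv M_T=\E M_T^2-\E M_0^2$, the energy balance gives (b).
For smooth $f$, (c) follows by testing with $f$ and $f^2$. The general case follows by approximation.
\end{proof}

\subsection{Upper Bounds on Oscillations}

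The next lemma expresses the $\frac12$-H\"older continuity of the scalar along trajectories.

\begin{lemma}\label{l:osc}
There is a random variable $Z$ with $\E Z^2\le C\kappa^\beta Q$ such that, almost surely, for all $0\le s_1\le s_2\le T$ and all finite $K\ge b(s_2)$,
\begin{equation}\label{e:osc}
  \bigl(\osc_{[s_1,s_2]}M\bigr)^2\le C\Bigl(K\int_{s_1}^{s_2}ab\rmd s+K^2\kappa^\beta+Z^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell$ range over the numbers $2^i\sqrt\kappa$ with $i\ge0$ an integer. Since $v$ is divergence free,
\[
  r_\ell:=(\partial_s+v\cdot\nabla+\kappa\Delta)\vt_\ell
  =\int_{\R^d}\nabla\varphi_\ell(y)\cdot\bigl(v(x)-v(x-y)\bigr)\bigl(\vt(x-y)-\vt(x)\bigr)\rmd y .
\]
Hence $|r_\ell|\le Cab\,\ell^{-\beta}$. Define $Z=\sum_\ell\sup_s|W^{\vt_\ell}_s|$. By Doob's inequality and \eqref{e:moll},
\[
  (\E Z^2)^{1/2}\le C\sum_\ell\sqrt\kappa\,\ell^{\beta-1}Q^{1/2}\le C\kappa^{\beta/2}Q^{1/2}.
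\]
By Lemma \ref{l:martingale}(c), the oscillation of $\vt_\ell(s,X_s)$ on $[s_1,s_2]$ is at most $C\ell^{-\beta}\int_{s_1}^{s_2}ab+2Z$.

Next consider $R_s=M_s-\vt_\ell(s,X_s)$. The process $R_s+\int_0^sr_\ell(s',X_{s'})\rmd s'$ is a martingale. Taking conditional expectations and using \eqref{e:moll}, we find
\[
  \operatorname*{ess\,sup}|R_s|\le\inf_{s_2\ge s}\Bigl(b(s_2)\ell^\beta+C\ell^{-\beta}\int_s^{s_2}ab\Bigr).
\]
The right side is deterministic. Apply this at all rational $s$, and approach any other time from the left by rationals. It follows that, almost surely, $|R_s|\le b(s_2)\ell^\beta+C\ell^{-\beta}\int_s^{s_2}ab$ for all $s\le s_2$ and all $\ell$. Therefore
\[
  \osc_{[s_1,s_2]}M\le2K\ell^\beta+C\ell^{-\beta}\int_{s_1}^{s_2}ab+2Z .
\]
Choosing the smallest $\ell$ with $K\ell^{2\beta}\ge\int_{s_1}^{s_2}ab$ gives \eqref{e:osc}.
\end{proof}

\subsection{Lower Bounds on Oscillations}

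We now quantify the classical covering argument which shows that Brownian paths have infinite $2$-variation (see \cite{Taylor}). It uses only that $M$ is a bounded continuous martingale.

\begin{lemma}\label{l:variation}
Let $n$ be a sufficiently large integer and let $G\subset[0,T]$ be a Borel set. Let $V$ be a random variable such that, almost surely,
\[
  \sum_I(\osc_IM)^2\le V
\]
for every family of at most $n4^n$ nondegenerate closed intervals $I\subset[0,T]$ with disjoint interiors, none of which is contained in $G$. Then
\[
  \E\int_{[0,T]\setminus G}\rmd\qv M\le\frac{4\,\E V}{\log n}+\frac Cn .
\]
\end{lemma}

\begin{proof}
By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, $M_s=M_0+B_{\qv M_s}$ for a Brownian motion $B$ on an extension of the probability space.
Consider the dyadic intervals $J\subset[0,n]$ of length $2^{-j}$ with $n<j\le2n$.
Let $\xi_J$ be the difference of the increments of $B$ over the two halves of $J$, divided by $|J|^{1/2}$.
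These are Wiener integrals of Haar functions, so they are independent standard Gaussians.
Call $J$ \emph{fast} if $\xi_J^2\ge\log n$. For large $n$ this has probability at least $n^{-2/3}$. A fast interval satisfies
\begin{equation}\label{e:fast}
  |J|\le\frac{4(\osc_JB)^2}{\log n}.
\end{equation}

Almost every point of $[0,n]$ lies in $n$ of the intervals under consideration. The set of points that lie in no fast interval thus has expected measure at most $ne^{-n^{1/3}}$.
Among the maximal fast intervals, let $\mathcal J$ consist of those contained in $[0,\qv M_T]$. The others cover at most $2^{-n}$ of $[0,\qv M_T]$.
Since $\E\qv M_T^2\le C$ by the Burkholder--Davis--Gundy inequality, we obtain
\begin{equation}\label{e:uncovered}
  \E\Bigl(\qv M_T-\sum_{J\in\mathcal J}|J|\Bigr)\le ne^{-n^{1/3}}+2^{-n}+\E(\qv M_T-n)_+\le\frac Cn .
\end{equation}

For $J\in\mathcal J$, let $I_J$ be the interval between the first times at which $\qv M$ reaches the endpoints of $J$.
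There are at most $n4^n$ such intervals, and their interiors are disjoint. Moreover $\int_{I_J}\rmd\qv M=|J|$ and $\osc_{I_J}M=\osc_JB$.
Those contained in $G$ contribute nothing to $\int_{[0,T]\setminus G}\rmd\qv M$. By \eqref{e:fast}, the others contribute at most $4V/\log n$. The rest of $[0,T]$ is controlled by \eqref{e:uncovered}.
\end{proof}

\subsection{Proof of Theorem \ref{t:endpoint}}

If $b$ is bounded independently of $\kappa$, the two lemmas with $G=\emptyset$ already exclude an anomaly. To obtain \eqref{e:endpoint} we also sort time intervals by the size of $b$.

Let $n$ be the largest integer with $32^n\le\kappa^{-\beta}$, and put $N=n4^n$ and $Y=4^n\kappa^\beta+Z^2$. For small $\kappa$, the integer $n$ is large and
\begin{equation}\label{e:Y}
  N\,\E Y\le Cn16^n\kappa^\beta Q\le CQ/n .
\end{equation}
The sets $F_j=\{b\le2^j\}$, $j\ge0$, are closed and contain $T$. The numbers
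\[
  w_j=2^j\int_{\{b>2^j\}}ab\rmd s\qquad\text{satisfy}\qquad w_j\le Q,\qquad\sum_{j\ge-1}w_j\le2Q .
\]
Choose $m\in\{1,\dots,n\}$ with $w_m\le2Q/n$.

\medskip
\emph{The exceptional set:}
If $O$ is a component of $[0,T]\setminus F_m$, then its right endpoint belongs to $F_m$. Lemma \ref{l:osc} gives
\begin{equation}\label{e:gap}
  (\osc_{\overline O}M)^2\le C2^m\int_Oab\rmd s+CY .
\end{equation}
Let $G$ be the union of the components with $2^m\int_Oab>Q/N$. There are at most $N$ of them, and they are deterministic. Hence
\begin{equation}\label{e:onG}
  \E\int_G\rmd\qv M=\sum_{O\subset G}\E|M_{\sup O}-M_{\inf O}|^2\le Cw_m+CN\,\E Y\le CQ/n .
\end{equation}

\emph{The remaining times:}
Take a family of intervals as in Lemma \ref{l:variation}.
If one of them, $I$, misses $F_m$, then it lies in a component that is not part of $G$. By \eqref{e:gap}, $(\osc_IM)^2\le CQ/N+CY$.

Otherwise, define the \emph{level} of $I$ to be the least $j\in\{0,\dots,m\}$ such that $I$ meets $F_j$. Let $s_I$ be the first point of $F_j\cap[\max I,T]$, and let $\hat I=[\min I,s_I)$.
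Then $b>2^{j-1}$ on $\hat I$, and Lemma \ref{l:osc} gives
\[
  (\osc_IM)^2\le C2^j\int_{\hat I}ab\rmd s+CY .
\]
If $I'$ is the next interval of the same level, then $s_I\le\max I'$, because $I'$ meets $F_j$. Thus each point belongs to at most two of the sets $\hat I$ of level $j$, and the corresponding terms $2^j\int_{\hat I}ab$ add up to at most $4w_{j-1}$.
Summing over all intervals, we see that Lemma \ref{l:variation} applies with $V=CQ+CNY$.

By \eqref{e:Y}, $\E V\le CQ$. Lemma \ref{l:martingale}(b), Lemma \ref{l:variation} and \eqref{e:onG} now yield
\[
  2\kappa\int_0^T|\nabla\theta^\kappa|_{L^2}^2\rmd t=\E\qv M_T\le\frac{CQ}{\log n}\le\frac{CQ}{\log\log\kappa^{-1}} .
\]
This proves the theorem.\hfill\qedsymbol

\section{Construction of the Example}\label{s:example}

In this section constants may depend on $\alpha,d,T,\eps$ and on the regularity exponents. They never depend on $\kappa$, on $\theta_0$ or on the scale indices.

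The Bessel function $J_0(z)=\frac1{2\pi}\int_0^{2\pi}e^{\mathrm iz\sin y}\rmd y$ equals $1-z^2/4+O(z^4)$ near zero, has modulus less than one for real $z\ne0$, and vanishes at infinity. So there is $c_0\in(0,\frac12)$ with
\begin{equation}\label{e:bessel}
  |J_0(z)|\le1-2c_0\min\{z^2,1\},\qquad z\in\R .
\end{equation}

\emph{Parameters:}
Let $A$ be a large integer. For $q\ge0$ put $\lambda_q=2^{q^2}$ and $\ell_q=2\pi/\lambda_q$. For $q\ge1$ put
\begin{gather*}
  \Lambda_q=\frac{\lambda_q}{\lambda_{q-1}}=2^{2q-1},\qquad
  \rho_q=\bigl\lceil q^{-2}\Lambda_q^{\beta_*}\bigr\rceil,\qquad
  h_q=\frac1{\rho_q\lambda_{q-1}},\\
  n_q=Aq^3\rho_q^2,\qquad N_q=dn_q,\qquad \delta_q=\exp(-c_0Aq^3/16).
\end{gather*}
Note that $1\le\rho_q\le\Lambda_q$. Since $N_q\le dAq^316^q$ and $\delta_q/\delta_{q+1}\ge\exp(3c_0Aq^2/16)$, we can fix $A$ so large that, for all $q\ge1$,
\begin{equation}\label{e:A}
  c_0A\ge256d,\qquad4(N_q+1)\delta_{q+1}\le\delta_q,\qquad\delta_q\le\tfrac12\lambda_{q-1}^{-2},\qquad4\delta_1^2\le\eps .
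\end{equation}
Define durations $\sigma_q$ and $\tau_q$ by
\begin{equation}\label{e:times}
  \sigma_q=\frac{\tau_q}{A^2q^3\Lambda_q^4},\qquad(N_q+1)\tau_{q+1}+N_q\sigma_q=\frac{\tau_q}2 .
\end{equation}
Since $N_q\sigma_q\le\tau_q/4$, we have $\tau_q/(8N_q)\le\tau_{q+1}\le\tau_q/(2N_q)$.
Set $t_q=\sum_{j\ge q}\tau_j\le2\tau_q$, and choose $\tau_1$ so that $t_1=T$.
Because $N_q$ is comparable to $q^{-1}\Lambda_q^{1-\alpha}$ and $\Lambda_q\le4^q$,
\begin{equation}\label{e:sizes}
  C^{-q}\,q!\,\lambda_q^{\alpha-1}\le\sigma_q\le\tau_q\le C^q\,q!\,\lambda_q^{\alpha-1}.
\end{equation}

\emph{The velocity field:}
A \emph{$q$-block} is a time interval of length $\tau_q$, divided from left to right into
\begin{itemize}
\item a \emph{pause} of length $\tau_q/4$;
\item $N_q+1$ intervals that are $(q+1)$-blocks, with consecutive ones separated by an interval of length $\sigma_q$, called a \emph{$q$-kick};
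\item a second pause of length $\tau_q/4$.
\end{itemize}
The lengths add up by \eqref{e:times}. We declare $[t_{q+1},t_q]$ to be a $q$-block for each $q\ge1$, and subdivide recursively.

Assign to the $q$-kicks in a $q$-block the directions $1,\dots,d,1,\dots$ in cyclic order, so that each direction occurs $n_q$ times.
Fix a nonnegative $\zeta\in C_c^\infty((0,1))$ of integral one. On a $q$-kick $[s,s+\sigma_q]$ with direction $i$, set
\begin{equation}\label{e:u}
  u(t,x)=\frac{h_q}{\sigma_q}\,\zeta\Bigl(\frac{t-s}{\sigma_q}\Bigr)\sin(\lambda_qx_{i+1})\,e_i,\qquad x_{d+1}:=x_1 .
\end{equation}
At all other times set $u=0$.

Let $u_q$ be the part of $u$ supported on the $q$-kicks, of which there are finitely many. It is smooth and divergence free. By \eqref{e:sizes}, $\sigma_q^{-1}\le C\lambda_q$ and
\[
  |u_q|_{L^\infty}+\lambda_q^{-1}|\nabla_{t,x}u_q|_{L^\infty}\le\frac{Ch_q}{\sigma_q}\le\frac{C^q}{q!}\lambda_q^{-\alpha}.
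\]
Hence $u=\sum_qu_q$ converges in $C^\alpha([0,T]\times\T^d)$.

As $u$ is bounded and divergence free, \eqref{e:ad} is well posed in $L^2$ for $\kappa>0$, the balance \eqref{e:energy} holds, and the solution operators are contractions on every $L^p$.
On any $q$-block, and also on $[0,t_q]$, the field $u$ is $\ell_q\Z^d$-periodic. The solution operators on those intervals therefore commute with translations by $\ell_q\Z^d$.

Finally, consider a $q$-kick starting at time $s$ with direction $i$. The derivatives $\partial_j\theta^\kappa$ with $j\ne i+1$ solve \eqref{e:ad}. The derivative $\partial_{i+1}\theta^\kappa$ solves it with the source $-(\partial_{i+1}u\cdot e_i)\,\partial_i\theta^\kappa$.
So the norm $\dot W^{1,p}$ grows at most by the factor $1+h_q\lambda_q$, and throughout the kick
\begin{equation}\label{e:kick}
  |\theta^\kappa(t)|_{\dot W^{1,p}}\le L_q|\theta^\kappa(s)|_{\dot W^{1,p}},\qquad
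  L_q:=2h_q\lambda_q\le2q^2\Lambda_q^{1-\beta_*}.
\end{equation}
For $\kappa=0$ the same bound holds in either direction of time.

\subsection{Dissipation Bounds}

Fix $\kappa>0$. All $q$-blocks carry the same velocity up to a shift in time, so they have a common solution operator $U_q$.
Let $\Pi_q$ be the Fourier projection onto $\{k\in\Z^d:|k|_\infty\le\lambda_q/4\}$. In particular $\Pi_0$ projects onto the constants. We write $\|\cdot\|$ for the operator norm on $L^2$.

\begin{proposition}[Blocks are low-pass filters]\label{p:filter}
For all $\kappa>0$ and $q\ge1$,
\begin{equation}\label{e:filter}
  \|U_q-\Pi_{q-1}U_q\Pi_{q-1}\|\le2\delta_q,\qquad\|U_q(1-\Pi_0)\|\le1-\tfrac14\lambda_{q-1}^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the condition
\begin{equation}\label{e:diffusive}
  \kappa\tau_q\lambda_{q-1}^2\ge64Aq^3 .
\end{equation}
By \eqref{e:sizes} it holds for all large $q$. We prove \eqref{e:filter} directly when \eqref{e:diffusive} holds, and deduce it from the statement for $q+1$ when \eqref{e:diffusive} fails. Downward induction then gives the result.
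Let $H=\exp(\kappa\tau_q\Delta/4)$ be the solution operator of a pause.

\medskip
\noindent\textbf{Case 1:} \eqref{e:diffusive} holds.
The symbol of $H$ is at most $\exp(-16Aq^3|k|^2/\lambda_{q-1}^2)$. Thus $\|(1-\Pi_{q-1})H\|\le\delta_q$ and $\|(1-\Pi_0)H\|\le\exp(-\lambda_{q-1}^{-2})$.
Since $U_q=HWH$ for a contraction $W$, both estimates follow.

\medskip
\noindent\textbf{Case 2:} \eqref{e:diffusive} fails.
Let $S_i$ be the solution operator of a $q$-kick with direction $i$. Then
\[
  U_q=H\,\bigl(U_{q+1}S_d\cdots U_{q+1}S_2\,U_{q+1}S_1\bigr)^{n_q}\,U_{q+1}H .
\]
Let $\tilde U$ be the same product with each $U_{q+1}$ replaced by $\Pi_qU_{q+1}\Pi_q$. All factors are contractions, so the inductive hypothesis and \eqref{e:A} give
\begin{equation}\label{e:replace}
  \|U_q-\tilde U\|\le2(N_q+1)\delta_{q+1}\le\delta_q/2 .
\end{equation}

The operators $U_{q+1}$ and $S_i$ commute with translations by $\ell_q\Z^d$. They therefore couple only frequencies that are congruent modulo $\lambda_q\Z^d$.
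No two distinct frequencies in the range of $\Pi_q$ are congruent, so $\Pi_qU_{q+1}\Pi_q$ and $\Pi_qS_i\Pi_q$ are Fourier multipliers.
Thus $\tilde U$ is a product of Fourier multipliers of modulus at most one. For each $i$, exactly $n_q$ of these factors are $\Pi_qS_i\Pi_q$.

Fix $k$ with $|k|_\infty\le\lambda_q/4$, choose $i$ with $|k_i|=|k|_\infty$, and let $z=h_q|k_i|\le\Lambda_q$. We estimate the symbol $m_i(k)$ of $\Pi_qS_i\Pi_q$.
On the kick, let $f$ solve \eqref{e:ad} with initial value $e^{\mathrm ik\cdot x}$, and let $g$ solve the equation without diffusion with final value $e^{\mathrm ik\cdot x}$.
Then $\int f\bar g\rmd x$ equals $J_0(z)$ at the start of the kick and $m_i(k)$ at its end. Its time derivative is $-\kappa\int\nabla f\cdot\nabla\bar g\rmd x$.
Using \eqref{e:kick}, \eqref{e:times}, \eqref{e:A} and the failure of \eqref{e:diffusive}, we get
\[
  |m_i(k)-J_0(z)|\le d\kappa\sigma_qL_q^2|k|_\infty^2=4d\kappa\sigma_q\lambda_q^2z^2
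  \le\frac{256d}{A}\,\frac{z^2}{\Lambda_q^2}\le c_0\min\{z^2,1\}.
\]
By \eqref{e:bessel}, $|m_i(k)|\le1-c_0\min\{z^2,1\}$. The symbol of $\tilde U$ vanishes for $|k|_\infty>\lambda_q/4$, so at every $k\in\Z^d$ its modulus is at most
\[
  \exp\bigl(-c_0n_q\min\{h_q^2|k|_\infty^2,1\}\bigr).
\]
For $|k|_\infty>\lambda_{q-1}/4$ this is at most $\delta_q$. For $k\ne0$ it is at most $\exp(-c_0Aq^3\lambda_{q-1}^{-2})\le1-\frac12\lambda_{q-1}^{-2}$.
Combining these bounds with \eqref{e:replace} and \eqref{e:A} proves \eqref{e:filter}.
\end{proof}

\subsection{Regularity Bounds}

Fix $p\in\{2,\infty\}$ and $\theta_0\in L^p$, and write $\theta=\theta^\kappa$. We measure regularity by the difference quotients
\[
  D_q(f)=\ell_q^{-1}\max_i|f(\cdot+\ell_qe_i)-f|_{L^p}\le|f|_{\dot W^{1,p}} .
\]
As long as $u$ is $\ell_q\Z^d$-periodic, these differences of $\theta$ solve \eqref{e:ad}. Hence
\begin{equation}\label{e:monotone}
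  D_q(\theta(t))\text{ is nonincreasing on every $q$-block and on }[0,t_q].
\end{equation}
The filter property lets us convert a difference quotient into a derivative. Put
\[
  \mathcal N(t)=|\theta(t)|_{\dot W^{1,p}}+|\theta_0|_{L^2}.
\]

\begin{lemma}\label{l:bernstein}
There is $C_0\ge1$ such that, if $q\ge1$ and $t$ is the right endpoint of a $(q+1)$-block, then
\[
  \mathcal N(t)\le C_0\bigl(D_q(\theta(t))+|\theta_0|_{L^2}\bigr).
\]
\end{lemma}

\begin{proof}
For each $j\ge q$, the block ends with a $(j+1)$-block followed only by pauses. The heat flow commutes with $\Pi_j$, so Proposition \ref{p:filter} gives $|(1-\Pi_j)\theta(t)|_{L^2}\le2\delta_{j+1}|\theta_0|_{L^2}$.
Applying the Cauchy--Schwarz inequality to the Fourier series of each $(\Pi_{j+1}-\Pi_j)\theta(t)$, we obtain
\begin{equation}\label{e:tail}
  |(1-\Pi_q)\theta(t)|_{\dot W^{1,\infty}}\le2\sum_{j\ge q}\lambda_{j+1}^{1+d/2}\delta_{j+1}|\theta_0|_{L^2}\le C|\theta_0|_{L^2}.
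\end{equation}

Now let $f=\Pi_q\theta(t)$. Choose $\psi\in C_c^\infty(\R)$ with $\psi(z)=\mathrm iz/(e^{\mathrm iz}-1)$ for $|z|\le\pi/2$.
Then $\partial_if$ is obtained from $\ell_q^{-1}(f(\cdot+\ell_qe_i)-f)$ by applying the multiplier $\psi(\ell_qk_i)$.
This multiplier is a convolution in $x_i$ with a kernel whose $L^1(\R)$ norm does not depend on $q$. Thus $|f|_{\dot W^{1,p}}\le CD_q(f)$.
By \eqref{e:tail}, $D_q(f)\le D_q(\theta(t))+C|\theta_0|_{L^2}$, and the lemma follows.
\end{proof}

A block contains many kicks, but the gradient grows by the factor \eqref{e:kick} only once per scale.

\begin{lemma}\label{l:nested}
Let $q\ge m\ge1$, and let $t$ belong to an $m$-block starting at time $s$. Then
\[
  D_q(\theta(t))\le\mathcal N(s)\prod_{j=m}^{q-1}(C_0L_j).
\]
\end{lemma}

\begin{proof}
We use induction on $q-m$. By \eqref{e:monotone}, $D_m(\theta)+|\theta_0|_{L^2}\le\mathcal N(s)$ throughout the block. This settles the case $q=m$.

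Let $q>m$. The same inequality and Lemma \ref{l:bernstein} give $\mathcal N\le C_0\mathcal N(s)$ at the right endpoint of each $(m+1)$-block inside our block.
Each of the $m$-kicks and each of the two pauses starts at such an endpoint or at $s$. By \eqref{e:kick}, we have $\mathcal N\le C_0L_m\mathcal N(s)$ on these kicks and pauses, which proves the claim there.
In particular this bound holds at the left endpoint of each $(m+1)$-block. The inductive hypothesis then proves the claim inside those blocks.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We have already checked that $u$ is divergence free and belongs to $C^\alpha([0,T]\times\T^d)$.

\medskip
\emph{Dissipation:}
Let $\theta_0$ have mean zero. Given $t>0$, choose $q$ with $t_q\le t$. Since $\theta(t_q)=U_q\theta(t_{q+1})$, the second estimate in \eqref{e:filter} gives $|\theta(t)|_{L^2}\le(1-\frac14\lambda_{q-1}^{-2})|\theta_0|_{L^2}$.
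By \eqref{e:energy}, the bound \eqref{e:anomaly} holds with $\chi(t)=\frac18\lambda_{q-1}^{-2}$.
At the final time, the first estimate in \eqref{e:filter} with $q=1$ gives $|\theta(T)|_{L^2}^2\le4\delta_1^2|\theta_0|_{L^2}^2\le\eps|\theta_0|_{L^2}^2$. So we may take $2\chi(T)=1-\eps$.

\medskip
\emph{Regularity:}
Choose exponents $\beta<\eta'<\eta<\gamma$. Since $\eta<\beta_*$, \eqref{e:kick} shows that $C_0L_j\le\Lambda_{j+1}^{1-\eta}$ for all but finitely many $j$. Hence
\begin{equation}\label{e:product}
  \prod_{j=m}^{q-1}(C_0L_j)\le C(\lambda_q/\lambda_m)^{1-\eta}\qquad\text{for all }q\ge m\ge1 .
\end{equation}
Given $t\in(0,T]$, choose $m$ with $t\in[t_{m+1},t_m]$, and put
\[
  \Gamma=|\theta_0|_{L^2}+\max_{1\le j\le m}\lambda_j^{\eta-1}D_j(\theta_0).
\]
For $q\le m$, \eqref{e:monotone} gives $D_q(\theta(t))\le D_q(\theta_0)$.
The time $t_{m+1}$ is the right endpoint of an $(m+1)$-block, so Lemma \ref{l:bernstein} and \eqref{e:monotone} give $\mathcal N(t_{m+1})\le C_0\Gamma\lambda_m^{1-\eta}$.
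For $q>m$ we apply Lemma \ref{l:nested} to $[t_{m+1},t_m]$ and use \eqref{e:product}. Altogether,
\[
  D_q(\theta(t))\le C\Gamma\lambda_q^{1-\eta}\qquad\text{for all }q\ge1 .
\]

Any $y\in[\ell_q,\ell_{q-1})$ has an expansion $y=\sum_{j\ge q}y_j\ell_j$ with integers $0\le y_j<\Lambda_j$.
Translation is continuous in $L^2$, and the $L^p$ norm is lower semicontinuous under $L^2$ convergence. The triangle inequality therefore gives
\[
  |\theta(t,\cdot+ye_i)-\theta(t)|_{L^p}\le\sum_{j\ge q}\Lambda_j\ell_jD_j(\theta(t))
  \le C\Gamma\sum_{j\ge q}4^j\lambda_j^{-\eta}\le C\Gamma\lambda_q^{-\eta'}\le C\Gamma y^{\eta'} .
\]
Since $\eta'>\beta$, the quantity $C(\Gamma+|\theta_0|_{L^p})$ bounds $|\theta(t)|_{C^\beta}$ when $p=\infty$, and bounds $|\theta(t)|_{H^\beta}$ when $p=2$.

It remains to estimate $\Gamma$. For $p=\infty$ we have $\Gamma\le C|\theta_0|_{C^\gamma}$, which proves \eqref{e:holder}.
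For either value of $p$ we have $D_j(\theta_0)\le\lambda_j|\theta_0|_{L^p}$, and so $\Gamma\le2\lambda_m^\eta|\theta_0|_{L^p}$.
By \eqref{e:sizes}, $t\le2\tau_m\le C^m\,m!\,\lambda_m^{\alpha-1}$. Consequently
\[
  t^{\frac\gamma{1-\alpha}}\lambda_m^\eta\le(C^mm!)^{\frac\gamma{1-\alpha}}\,2^{-(\gamma-\eta)m^2}\le C,
\]
which proves \eqref{e:smoothing}. The bound in $L^2([0,T];H^\beta)$ follows because $\gamma/(1-\alpha)<\frac12$.\hfill\qedsymbol

\section{Discussion: Monofractal Scaling}\label{s:discussion}

In its monofractal form, the Obukhov--Corrsin theory predicts bounds on the structure functions of the type
\begin{equation}\label{e:structure}
  \int_{\T^d}|\theta^\kappa(t,x+y)-\theta^\kappa(t,x)|^p\rmd x\le\bigl(C_p|y|^{\beta_*}\bigr)^p
\end{equation}
for every $p<\infty$, uniformly in $t$ and $\kappa$.
By Theorem \ref{t:main}, anomalous dissipation is compatible with these bounds, even with $C_p$ independent of $p$, once $\beta_*$ is replaced by any smaller number.
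By Theorem \ref{t:endpoint}, if $u\in L^1_tC^\alpha_x$ and the dissipation is anomalous, then \eqref{e:structure} itself can hold only if $C_p\to\infty$ as $p\to\infty$.
In this sense an anomaly forces the normalized increments of the scalar to be unbounded, although it does not force their scaling exponents below the predicted values.

Our example does not have every property of the earlier ones. It vanishes on a dense set of times, unlike the fields in \cite{AV,BSW}, and we do not show that it dissipates all of the energy, as the fields in \cite{HR1,HR2} do. We also do not know whether the rate in \eqref{e:endpoint} is attained.

\begin{question}
Is the factor $1/\log\log\kappa^{-1}$ in Theorem \ref{t:endpoint} optimal? Can a $C^\alpha$ velocity field satisfy \eqref{e:holder} for all $\beta<\gamma<\beta_*$ and also give $|\theta^\kappa(T)|_{L^2}\to0$ for every mean-zero datum?
\end{question}

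\end{document}
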